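\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{cnstr}[thm]{Construction}
\newtheorem{rec}[thm]{Recollection}
\newtheorem{exm}[thm]{Example}
\newtheorem{nul}[thm]{}

\newcommand{\bS}{\mathbf{S}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lef}{Lef}
\DeclareMathOperator{\colim}{colim}

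\title[The Becker--Gottlieb transfer is not transitive]{Green functors and the failure of transitivity for the Becker--Gottlieb transfer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Becker--Gottlieb transfer of a composite of fibrations with finite fibers need not be the composite of the transfers. Using the Green functor of free loop spaces, we characterize the fibrations whose pullbacks compose correctly with every other fibration over a finite base; among finite coverings, only the trivial ones do. Transitivity fails in every positive degree, so the degree zero theorem of Klein, Malkiewich, and Ramzi is optimal. It also fails in every nonzero homology theory, for highly connected spaces, and for fibers that are closed manifolds. Finally, we prove that no other natural, normalized, additive transfer on ordinary cohomology is transitive.
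\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\setcounter{section}{-1}

\section{Summary}

Suppose $f\colon X\to Y$ is a map of spaces whose homotopy fibers are finitely dominated, and write $\bS[X]=\Sigma^\infty_+X$. Becker and Gottlieb \cite{BG} attach to $f$ a stable map in the opposite direction,
\[\tau_f\colon\bS[Y]\to\bS[X].\]
If $f$ is a finite covering, this is the sum over the sheets. If $Y$ is a point and $X$ is connected, it is the Euler characteristic of $X$. The construction has most of the formal properties one could want.
\begin{itemize}
\item It commutes with base change.
\item It commutes with external products.
\item It is additive for pushouts of spaces over $Y$.
\end{itemize}

The guiding idea of Barwick, Glasman, and Shah \cite{BGS} is that pushforwards, pullbacks, base change, and a compatible external product form a single structure, a \emph{Green functor} on a category of spans. For the transfers to make each multiplicative cohomology theory into a Green functor, one more property is needed. If $g\colon Y\to Z$ is a second map with finitely dominated fibers, one needs \emph{transitivity}:
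\begin{equation}\tag{$\ast$}\label{eq:trans}
\tau_{gf}\simeq\tau_f\circ\tau_g.
\end{equation}

Whether \eqref{eq:trans} always holds is the functoriality problem for the transfer. It holds for coverings, and for bundles with compatible compact Lie structure groups \cite[\S IV.7]{LMS}. General proofs were offered by Haugseng \cite{Hau} and by Klein and Malkiewich \cite{KM}, but both were later withdrawn. Klein, Malkiewich, and Ramzi \cite{KMR} then proved \eqref{eq:trans} on $\pi_0$, and Carmeli, Cnossen, Ramzi, and Yanovski \cite{CCRY} studied the general case and left it open. We know of no later resolution.

In this paper we show that \eqref{eq:trans} is false, and we identify what obstructs it. The transfer is extracted from an honest Green functor, whose value at $X$ is built from the free loop space $LX$: one includes the constant loops, transfers, and evaluates loops at the base point. So the difference between the two sides of \eqref{eq:trans} comes from the nonconstant loops that the transfer along $g$ produces. For each $k\geq2$ we build a \emph{test fibration} over $S^k$, with fiber $(S^1\times S^k)\vee S^N$, whose transfer produces the identity loop of $S^1$. Every family of loops in every space is obtained from that loop by an external product and a pushforward. The Green functor structure therefore turns this one computation into a necessary and sufficient condition.

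Here is what we prove.
\begin{itemize}
\item All pullbacks $f$ of a given fibration satisfy \eqref{eq:trans}, for all $g$ with finite base, if and only if an explicit invariant of its monodromy vanishes (Th.~\ref{thm:criterion}). A finite covering has this property only if it is trivial (Cor.~\ref{cor:covers}).
\item For every $k\geq1$ there is an example with $Z=S^k$ and $f$ a finite covering in which the two sides of \eqref{eq:trans} differ on $\pi_k$ (Ths.~\ref{thm:explicit} and \ref{thm:circle}). For $k\geq2$ they differ rationally.
\item There is a single example in which they differ in every nonzero homology theory (Th.~\ref{thm:explicit}).
\item They can differ rationally when all the spaces and fibers are as highly connected as one likes (Th.~\ref{thm:connected}), and also when the fibers have the homotopy types of closed smooth manifolds (Th.~\ref{thm:manifold}).
\item No change of definition helps: ordinary cohomology admits no transfers at all that are natural, normalized, additive, and transitive (Th.~\ref{thm:nogo}).
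\end{itemize}
The proof of the last statement uses no free loop spaces. A reader who wants only a counterexample may read \S\ref{sec:realize}, Cnstr.~\ref{cnstr:test}, \ref{nul:covers}, and \S\ref{sec:nogo}.

\subsection*{Warning} Our maps $g$ are fibrations, and we specify their fibers only up to homotopy equivalence. Nothing here conflicts with transitivity for smooth bundles. Also, the failure occurs already in the homotopy category. So we use the structure described in \cite{BGS} only at that level, where it can be checked directly, and we do not need its higher coherences.

\section{The Green functor of free loop spaces}

\begin{ntn} We work in the $\infty$-category of spaces, so all fibers, pullbacks, and pushouts are homotopical. A space is \emph{finite} if it is equivalent to a finite CW complex. A map is \emph{finite} if its fibers are finite, and \emph{perfect} if they are finitely dominated. Both classes of maps are stable under pullback and composition. We use the same letter for a map of spaces and for the induced map of suspension spectra. Homology has integer coefficients unless we say otherwise.

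Write $c\colon X\to LX$ for the inclusion of the constant loops and $e\colon LX\to X$ for evaluation at the base point, so that $ec=\id$.
\end{ntn}

\begin{cnstr} For a space $X$, let $\PP(X)$ be the $\infty$-category of compact objects of $\Fun(X,\Sp)$. Each point $a\in X$ gives an object $G_a=a_!\bS$, and $a\mapsto G_a$ exhibits $\PP(X)$ as the free idempotent complete stable $\infty$-category on $X$. Thus an exact functor $\PP(X)\to\PP(B)$ is the same thing as a local system $X\to\PP(B)$, and we will not distinguish the two. If $X$ is pointed and connected, we write $G_X$ or $G$ for the object attached to the base point. It generates $\PP(X)$, and $\End(G)\simeq\bS[\Omega X]$.

Any map $h$ induces a pushforward $h_!$. A perfect map $f\colon X\to Y$ also induces a pullback $f^\ast\colon\PP(Y)\to\PP(X)$, because $f^\ast G_b$ is the pushforward of the constant local system on the fiber over $b$, which is compact. For a pullback square
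\begin{equation}\tag{$\square$}\label{eq:square}
\begin{array}{ccc}
X'&\xrightarrow{\ h'\ }&X\\
{\scriptstyle f'}\big\downarrow&&\big\downarrow{\scriptstyle f}\\
Y'&\xrightarrow{\ h\ }&Y
\end{array}
\end{equation}
we have $h'_!f'^\ast\simeq f^\ast h_!$. There is also an external product $\PP(X)\otimes\PP(K)\simeq\PP(X\times K)$, under which $(h\times\id)_!\simeq h_!\otimes\id$ and $(f\times\id)^\ast\simeq f^\ast\otimes\id$.
\end{cnstr}

This is the analogue for spaces of the structure on perfect complexes that is studied in \cite{BGS}. We apply topological Hochschild homology to it.

\begin{rec}\label{rec:thh} We use the following facts, for which see \cite{LM} and \cite{CCRY}.
\begin{enumerate}
\item The functor $\THH$ is symmetric monoidal and Morita invariant. It carries direct sums of exact functors to sums, and suspension to $-1$.
\item There is an equivalence $\THH(\PP(X))\simeq\bS[LX]$, natural for pushforwards and compatible with products. For connected $X$ it is the usual identification of the cyclic bar construction of $\Omega X$ with $LX$.
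\item For a perfect map $f\colon X\to Y$, write
\[f^!=\THH(f^\ast)\colon\bS[LY]\to\bS[LX].\]
By a theorem of Lind and Malkiewich \cite{LM}, $\tau_f\simeq e\circ f^!\circ c$.
\end{enumerate}
From now on, equations between maps of spectra are equations of homotopy classes. The identities among the functors above give the identities of a Green functor:
\[(gf)^!=f^!\circ g^!,\qquad Lh'\circ f'^!=f^!\circ Lh,\qquad(f\times\id)^!=f^!\wedge\id.\]
\end{rec}

\begin{dfn} The \emph{defect} of a perfect map $f\colon X\to Y$ is the map
\[\delta_f=e\circ f^!-\tau_f\circ e=e\circ f^!\circ(1-ce)\colon\bS[LY]\to\bS[X].\]
\end{dfn}

\begin{lem}\label{lem:defect} Suppose $f\colon X\to Y$ is perfect.
\begin{enumerate}
\item For any perfect map $g\colon Y\to Z$, we have $\tau_{gf}-\tau_f\tau_g=\delta_f\circ g^!\circ c$.
\item For any pullback square \eqref{eq:square}, we have $h'\circ\tau_{f'}=\tau_f\circ h$ and $h'\circ\delta_{f'}=\delta_f\circ Lh$.
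\item For any space $K$, we have $\delta_{f\times\id_K}=\delta_f\wedge e$.
\end{enumerate}
\end{lem}
\begin{proof} We have $\tau_{gf}=ef^!g^!c$ and $\tau_f\tau_g=\tau_feg^!c$, which gives (1). Base change and the naturality of $c$ and $e$ give (2). For (3), use $ece=e$ to compute
\[(e\wedge e)(f^!\wedge\id)(1-ce\wedge ce)=ef^!\wedge e-ef^!ce\wedge e.\qedhere\]
\end{proof}

\section{Fibrations from exact functors}\label{sec:realize}

We need finite maps $g$ for which $g^\ast$ is under control. We obtain them as families of wedges of spheres over a fixed space, as in Waldhausen's description of $A$-theory \cite{Wal}.

\begin{ntn} A \emph{retractive space} over $B$ is a space over $B$ with a section, or equivalently a local system of pointed spaces on $B$. Write $\Sigma^\infty_B$ for the fiberwise suspension spectrum. It commutes with pushforward and pullback in $B$. The space $B\vee S^n$ is retractive over $B$, and $\Sigma_B^\infty(B\vee S^n)\simeq\Sigma^nG_B$.
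\end{ntn}

\begin{lem}\label{lem:range} Suppose $W$ and $W'$ are retractive spaces obtained from $B$ by attaching finitely many cells of dimensions between $N$ and $N+d$, where $N\geq d+2$. Then
\[\Map(W,W')\to\Map(\Sigma^\infty_BW,\Sigma^\infty_BW')\]
is $(N-d-1)$-connected.
\end{lem}
\begin{proof} The fibers $W'_b$ are $(N-1)$-connected, so $W'_b\to\Omega^\infty\Sigma^\infty W'_b$ is $(2N-1)$-connected by the Freudenthal theorem. The claim follows by induction over the cells of $W$, whose dimensions are at most $N+d$.
\end{proof}

\begin{prp}\label{prp:realize} Suppose $Z$ and $B$ are pointed connected finite spaces, and suppose $\Phi\colon\PP(Z)\to\PP(B)$ is an exact functor such that $\Phi(G_Z)$ is a finite sum $\bigoplus_i\Sigma^{n_i}G_B$. Then for every large even $N$ there is a retractive space
\[(g,r)\colon Y\to Z\times B\]
with the following properties.
\begin{enumerate}
\item The fibers of $g$ are equivalent to $B\vee\bigvee_iS^{N+n_i}$. In particular, $g$ is finite.
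\item The functor $r_!g^\ast$ is the direct sum of $\Sigma^N\Phi$ and a constant local system.
\item The maps $Lr\circ g^!$ and $\THH(\Phi)$ agree on homology in positive degrees.
\end{enumerate}
\end{prp}
\begin{proof} Let $F$ be the retractive space $B\vee\bigvee_iS^{N+n_i}$. By Lm.~\ref{lem:range}, the connectivity of the map
\[\mathrm{B}\Aut(F)\to\mathrm{B}\Aut(\Sigma^\infty_BF)\]
exceeds $\dim Z$ when $N$ is large. So the local system $\Sigma^N\Phi$ lifts to a local system $z\mapsto Y_z$ of retractive spaces over $B$. This is a retractive space $Y$ over $Z\times B$, and it satisfies (1).

By base change, $r_!g^\ast G_z$ is the pushforward of the constant local system $\bS_{Y_z}$ along $Y_z\to B$. The section splits this as $\bS_B\oplus\Sigma^\infty_BY_z$, naturally in $z$. This proves (2). A constant local system factors through $\PP(\ast)$, whose $\THH$ is $\bS$. Since $N$ is even, (3) follows from \ref{rec:thh}(1).
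\end{proof}

We say that $Y$ \emph{realizes} $\Phi$. When $Z$ is a sphere, the functors $\Phi$ are easy to list.

\begin{ntn}\label{ntn:clutch} Suppose $k\geq2$. A local system on $S^k$ with value $V$ at the base point is classified by an element of $\pi_{k-1}(\Aut(V),\id)$. Subtracting the identity identifies this group with $\pi_{k-1}\End(V)$. We call the resulting element the \emph{clutching class}, and we write $\Phi_a$ for the local system with clutching class $a$.

Let $x\in\pi_{k-1}\bS[\Omega S^k]$ be the clutching class of the identity functor of $\PP(S^k)$. Then $\Phi_a$ induces a ring map $\bS[\Omega S^k]\to\End(V)$ that carries $x$ to $a$. By the Bott--Samelson theorem, $\bS[\Omega S^k]$ is the free $E_1$ ring on $x$. Its chain algebra is therefore the free differential graded algebra $\ZZ[x]$, and a map out of this algebra is determined up to homotopy by the homology class to which it sends $x$.
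\end{ntn}

\begin{lem}\label{lem:diagonal} Suppose $k\geq2$, and suppose $\Lambda$ is an abelian group. Suppose that to each local system $\Psi\colon Z\to\PP(S^k)$ with values equivalent to $G^{\oplus n}$, where $Z$ is $S^k$ or $S^k\vee S^k$, we assign a class $\kappa(\Psi)\in H^k(Z;\Lambda)$. Assume that $\kappa$ is invariant under equivalence and natural in $Z$. Then $\kappa(\Phi_{Ax})=0$ for every $n\times n$ integer matrix $A$ with zero diagonal.
\end{lem}
\begin{proof} Naturality for the pinch map and the two inclusions $S^k\to S^k\vee S^k$ shows that $A\mapsto\kappa(\Phi_{Ax})$ is additive. Conjugation by $\mathrm{GL}_n(\ZZ)$ does not change the equivalence class of $\Phi_{Ax}$. For $i\neq j$ the matrix units satisfy
\[(1+E_{ij})E_{jj}(1+E_{ij})^{-1}=E_{jj}+E_{ij}.\]
So our additive function vanishes on each such $E_{ij}$.
\end{proof}

\section{The test fibration}

In this section, fix $k\geq2$.

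\begin{cnstr}\label{cnstr:test} Identify $\pi_0\End(G_{S^1})$ and $\pi_0\bS[LS^1]$ with $\ZZ[t^{\pm1}]$, where $t$ is the class of the identity loop. Let
\[\Theta=\Phi_{tx}\colon\PP(S^k)\to\PP(S^1\times S^k)\]
be the local system with value $G$ and clutching class $tx$. Choose a retractive space
\[(g_k,r_k)\colon Y_k\to S^k\times(S^1\times S^k)\]
that realizes $\Theta$. We call $g_k$ the \emph{test fibration}. Its fiber is $(S^1\times S^k)\vee S^N$.
\end{cnstr}

\begin{nul}\label{nul:covers} Let $h\colon S^1\times S^k\to S^k$ be the projection, and for $n\geq2$ let $q$ be the connected $n$-fold covering of $S^1\times S^k$ by itself, so that $hq=h$. The functor $h_!$ sends $t$ to $1$. The functor $h_!q^\ast$ sends $G$ to $G^{\oplus n}$, it sends $t$ to a cyclic permutation matrix $C$, and it sends $x$ to the scalar matrix $x$. Hence
\[h_!\Theta\simeq\Phi_x\simeq\id\qquad\text{and}\qquad h_!q^\ast\Theta\simeq\Phi_{Cx}.\]
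The diagonal of $C$ is zero. This is the mechanism behind the simplest counterexamples.
\end{nul}

Write $\bS^k=\Sigma^k\bS$. Let $\iota\colon\bS^k\to\bS[S^k]$ and $\pi\colon\bS[S^k]\to\bS^k$ be the inclusion and projection for the splitting $\bS[S^k]\simeq\bS\oplus\bS^k$.

\begin{prp}\label{prp:key} The composite
\[\bS^k\xrightarrow{\ c\iota\ }\bS[LS^k]\xrightarrow{\ \THH(\Theta)\ }\bS[LS^1]\wedge\bS[LS^k]\xrightarrow{\ \id\wedge\pi e\ }\bS[LS^1]\wedge\bS^k\]
is the $k$-fold suspension of the class $t$ of the identity loop. The same is true with $Lr_k\circ g_k^!$ in place of $\THH(\Theta)$.
\end{prp}
\begin{proof} Since $\pi_0\bS[LS^1]=H_0(LS^1)$, we may compute in homology. The second assertion then follows from the first by Pr.~\ref{prp:realize}(3). By \ref{ntn:clutch}, $\THH(\Theta)$ induces the map on Hochschild homology associated with the map of graded rings
\[\ZZ[x]\to\ZZ[t^{\pm1}]\otimes\ZZ[x],\qquad x\mapsto tx.\]

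Only the component in $\HH_0(\ZZ[t^{\pm1}])\otimes\HH_k(\ZZ[x])$ contributes to our composite. On Hochschild chains, the projection to this component multiplies all the powers of $t$ together. Give $x$ weight $1$. Then a class $y$ of weight $n$ is carried to $t^n\otimes y$.

The Hochschild homology of the tensor algebra $\ZZ[x]$ is computed by a complex whose basis consists of the elements $x^n$, in degree $n(k-1)$, and the elements $x^{n-1}\otimes x$ for $n\geq1$, in degree $n(k-1)+1$ \cite[\S3.1]{Loday}. So
\[c_\ast[S^k]=y_1+y_2,\]
where $y_1$ is a multiple of $1\otimes x$, and $y_2$ is a multiple of $x^2$ that is zero unless $k=2$. The class $y_2$ comes from $\Omega S^k$, so $e_\ast y_2=0$. As $ec=\id$, we get $e_\ast y_1=[S^k]$. The image of $[S^k]$ is thus
\[t\otimes e_\ast y_1+t^2\otimes e_\ast y_2=t\otimes[S^k].\qedhere\]
\end{proof}

\section{A criterion for transitivity}

Now we take external products with the test fibration.

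\begin{dfn} Suppose $T$ is a space and $p\colon E\to T\times S^1$ is a perfect map. Let $\ell\colon T\to L(T\times S^1)$ be adjoint to the identity. The \emph{monodromy defect} of $p$ is
\[\mu_p=\delta_p\circ\ell\colon\bS[T]\to\bS[E].\]
\end{dfn}

One may regard $p$ as a family, indexed by $T$, of spaces with a self-equivalence. Informally, $\mu_p$ compares the fixed points of these self-equivalences with those of the identity. We will need only the following case of this interpretation.

\begin{lem}\label{lem:lefschetz} Suppose $p\colon E\to S^1$ is perfect, with fiber $F$ and monodromy $\gamma$. Then the composite of $\mu_p$ with $\bS[E]\to\bS$ has degree $\Lef(\gamma)-\chi(F)$, where $\Lef$ is the Lefschetz number.
\end{lem}
\begin{proof} Let $a\colon E\to\ast$ be the collapse. Then $aep^!=\THH(a_!p^\ast)$. The functor $a_!p^\ast$ carries $G$ to $\bS[F]$ and $t$ to $\gamma$. The class in $\pi_0\THH(\bS)=\ZZ$ of an endomorphism of a finite spectrum is its Lefschetz number. Finally, $(1-ce)(t)=t-1$.
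\end{proof}

\begin{prp}\label{prp:factor} Suppose $k\geq2$, and suppose $p\colon E\to T\times S^1$ is perfect. Set
\[g=\id_T\times g_k\colon T\times Y_k\to T\times S^k.\]
Let $f\colon X\to T\times Y_k$ be the pullback of $p\times\id_{S^k}$ along $r=\id_T\times r_k$, and let $r'\colon X\to E\times S^k$ be the projection. Then the composite
\[\bS[T]\wedge\bS^k\xrightarrow{\id\wedge\iota}\bS[T\times S^k]\xrightarrow{\tau_{gf}-\tau_f\tau_g}\bS[X]\xrightarrow{(\id\wedge\pi)r'}\bS[E]\wedge\bS^k\]
is $\Sigma^k\mu_p$.
\end{prp}
\begin{proof} The three parts of Lm.~\ref{lem:defect} and the identity $g^!=\id\wedge g_k^!$ give
\[r'\circ(\tau_{gf}-\tau_f\tau_g)=(\delta_p\wedge e)\circ Lr\circ g^!\circ c=(\delta_p\wedge e)\circ\bigl(c_T\wedge(Lr_k\circ g_k^!\circ c)\bigr).\]
By Pr.~\ref{prp:key}, the composite in question is therefore the $k$-fold suspension of $\delta_p\circ(c_T\wedge t)$. Under $L(T\times S^1)=LT\times LS^1$, the map $c_T\wedge t$ is $\ell$.
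\end{proof}

\begin{thm}\label{thm:criterion} Suppose $p\colon E\to B$ is a perfect map, $R$ is a spectrum, and $k\geq2$. The following are equivalent.
\begin{enumerate}
\item For every finite space $Z$, every perfect map $g\colon Y\to Z$, and every pullback $f\colon X\to Y$ of $p$, we have $R\wedge\tau_{gf}=R\wedge\tau_f\tau_g$.
\item The same holds whenever $g=\id_T\times g_k$ for a finite space $T$.
\item For every finite space $T$ and every map $T\times S^1\to B$, the pullback $p'$ of $p$ satisfies $R\wedge\mu_{p'}=0$.
\end{enumerate}
\end{thm}
\begin{proof} Condition (2) is a special case of (1), and (2) implies (3) by Pr.~\ref{prp:factor}.

Assume (3), and let $f$ and $g$ be as in (1). The space $LY$ is a filtered colimit of finite spaces, and $\bS[Z]$ is compact. So there are a finite space $T$, a map $u\colon T\to LY$, and a stable map $v\colon\bS[Z]\to\bS[T]$ with $g^!c=uv$. Let $\lambda\colon T\times S^1\to Y$ be adjoint to $u$, so that $u=L\lambda\circ\ell$. Let $p'$ be the pullback of $f$ along $\lambda$, and let $\lambda'$ be the map of total spaces. By Lm.~\ref{lem:defect},
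\[\tau_{gf}-\tau_f\tau_g=\delta_f\circ L\lambda\circ\ell\circ v=\lambda'\circ\mu_{p'}\circ v.\]
Since $p'$ is also a pullback of $p$, this vanishes after smashing with $R$.
\end{proof}

\begin{cor}\label{cor:covers} Take $R=\bS$ or $R=H\QQ$. If $p$ satisfies the conditions of Th.~\ref{thm:criterion}, then the monodromy around every loop in $B$ has Lefschetz number equal to the Euler characteristic of the fiber. A finite covering of a connected space satisfies these conditions if and only if it is trivial.
\end{cor}
\begin{proof} The first claim follows from Lm.~\ref{lem:lefschetz}. For a covering, it says that every loop fixes every sheet, so the covering is trivial. Conversely, a product projection has zero defect, by Lm.~\ref{lem:defect}(3) applied to a map to a point.
\end{proof}

\begin{exm} The conditions do not force a general fibration to be trivial. For any perfect map $p\colon E\to B$, the defect of $E\times S^1\to B$ is the smash product of $\delta_p$ with the transfer of $S^1\to\ast$. That transfer is $\chi(S^1)=0$, so $E\times S^1\to B$ satisfies the conditions.
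\end{exm}

\begin{thm}\label{thm:explicit} Suppose $k\geq2$, and let $g=g_k\colon Y_k\to S^k$.
\begin{enumerate}
\item There is a double covering $f\colon X\to Y_k$ such that $\tau_{gf}$ and $\tau_f\tau_g$ differ on $H_k(S^k;\QQ)$, and hence on $\pi_k\bS[S^k]$.
\item There is a flat $2$-torus bundle $f\colon X\to Y_k$ such that the identity of $\bS^k$ factors through $\tau_{gf}-\tau_f\tau_g$. Consequently, $\tau_{gf}$ and $\tau_f\tau_g$ induce different maps in every nonzero homology theory and every nonzero cohomology theory.
\end{enumerate}
\end{thm}
\begin{proof} Take $T=\ast$ in Pr.~\ref{prp:factor}. By Lm.~\ref{lem:lefschetz}, the self-map of $\bS^k$ of degree $\Lef(\gamma)-\chi(F)$ factors through $\tau_{gf}-\tau_f\tau_g$. For the connected double covering of $S^1$, this degree is $-2$. For the torus bundle over $S^1$ with monodromy $\left(\begin{smallmatrix}1&-1\\1&0\end{smallmatrix}\right)$, it is $(1-1+1)-0=1$.
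\end{proof}

\section{Fibrations over the circle}

The theorem of \cite{KMR} and Th.~\ref{thm:explicit} leave only $\pi_1$ undecided. Over the circle, a clutching map is a unit of an integral group ring, and these are scarce. We manufacture one from a congruence.

\begin{cnstr}\label{cnstr:unit} Let $C_8$ be cyclic of order $8$ with generator $s$, and write $\alpha=s+s^{-1}$. Consider
\[w=1-3(1-s^4)(3+2\alpha)\qquad\text{and}\qquad w'=1-3(1-s^4)(3-2\alpha)\]
in $\ZZ[C_8]$. On the factor of $\QQ[C_8]$ where $s^4=1$, both are equal to $1$. On the factor where $s^4=-1$, we have $\alpha^2=2$, and they are $-17-12\alpha$ and $-17+12\alpha$. As $17^2-2\cdot12^2=1$, we have $ww'=1$.

Let $\rho\colon\Sigma_3\to\mathrm{GL}_2(\ZZ)$ be an integral form of the two-dimensional irreducible representation, and let
\[\varepsilon=\frac13\sum_{\sigma\in\Sigma_3}\rho(\sigma^{-1})_{11}\,\sigma\in\QQ[\Sigma_3].\]
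By Fourier inversion, $\varepsilon$ is an idempotent that has rank $1$ on $\rho$ and vanishes on both one-dimensional representations. Put $\Gamma=\Sigma_3\times C_8$. Since $w\equiv w'\equiv1$ modulo $3$, the element
\[v=1+(w-1)\varepsilon\]
is a unit of $\ZZ[\Gamma]$, with inverse $1+(w'-1)\varepsilon$. Its image in $\ZZ[\Gamma^{\mathrm{ab}}]$ is $1$.
\end{cnstr}

\begin{thm}\label{thm:circle} There are a finite map $g\colon Y\to S^1$ and a threefold covering $f\colon X\to Y$ such that $\tau_{gf}$ and $\tau_f\tau_g$ differ on $H_1(S^1)$, and hence on $\pi_1\bS[S^1]$.
\end{thm}
\begin{proof} Choose a connected finite space $B$ with fundamental group $\Gamma$. Let $\Phi\colon S^1\to\PP(B)$ have value $G$ and monodromy $v$, and let $(g,r)\colon Y\to S^1\times B$ realize $\Phi$. Let $q\colon B'\to B$ be the covering that corresponds to $\Sigma_2\times C_8\subset\Gamma$. Let $f\colon X\to Y$ be its pullback, with projection $r'\colon X\to B'$.

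For a local system $\Psi\colon S^1\to\PP(K)$, write
\[\omega(\Psi)=(e\circ\THH(\Psi)\circ c)_\ast[S^1]\in H_1(K).\]
This is natural in $K$, and it vanishes when $\Psi$ is constant. By Pr.~\ref{prp:realize}(3) and base change,
\[(r'\tau_f\tau_g)_\ast[S^1]=(\tau_q)_\ast\,\omega(\Phi)\qquad\text{and}\qquad(r'\tau_{gf})_\ast[S^1]=\omega(q^\ast\Phi).\]
The map $B\to\mathrm{B}\Gamma^{\mathrm{ab}}$ is an isomorphism on $H_1$, and the pushforward of $\Phi$ along it is constant. Hence $\omega(\Phi)=0$. It remains to see that $\omega(q^\ast\Phi)\neq0$.

Let $j\colon B'\to\mathrm{B}C_8$ classify the projection. The value of $j_!q^\ast\Phi$ is free of rank $3$, and its monodromy $A\in\mathrm{GL}_3(\ZZ[C_8])$ is the action of $v$ on $\ZZ[\Sigma_3/\Sigma_2]\otimes\ZZ[C_8]$. The idempotent $\varepsilon$ has rank $1$ on $\QQ[\Sigma_3/\Sigma_2]$, so $\det A=w$.

Up to sign, $c_\ast[S^1]$ is the Hochschild class $t^{-1}\otimes t$. Its image in $\HH_1(\ZZ[C_8])=\Omega^1_{\ZZ[C_8]}$ is
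\[\tr(A^{-1}dA)=w^{-1}dw.\]
On the cyclic bar construction, $e$ forgets the zeroth coordinate. So it sends $s^a\,d(s^b)$ to $b\in\ZZ/8=H_1(\mathrm{B}C_8)$. Since $w^{-1}$ has augmentation $1$, the image of $w^{-1}dw$ is the derivative of $w$ with respect to $s$ at $s=1$. This is
\[-3\cdot(-4)\cdot7=84\equiv4\pmod 8.\]
Thus $j_\ast\omega(q^\ast\Phi)\neq0$.
\end{proof}

\section{Highly connected fibers and manifold fibers}

The examples so far exploit the fundamental group, and the fibers of $g$ do not satisfy Poincar\'e duality. Either feature can be removed.

\begin{lem}\label{lem:highdefect} For every $m\geq1$ there are a finite map $p\colon E\to S^{2m+1}$ with $2m$-connected fibers, a map $a\colon E\to S^{4m+1}$, and a class $y\in H_{4m+1}(LS^{2m+1})$ such that $(a\delta_p)_\ast y$ generates $H_{4m+1}(S^{4m+1})$.
\end{lem}
\begin{proof} Write $\ZZ[u]$ and $\ZZ[x]$ for the chain algebras of $\Omega S^{2m+1}$ and $\Omega S^{4m+1}$, so that $u$ has degree $2m$ and $x$ has degree $4m$. Let $\Xi\colon S^{2m+1}\to\PP(S^{4m+1})$ have value $V=G\oplus\Sigma^{2m}G$ and clutching class
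\[U=\begin{pmatrix}0&x\\1&0\end{pmatrix}\in\pi_{2m}\End(V).\]
Let $(p,a)\colon E\to S^{2m+1}\times S^{4m+1}$ realize $\Xi$, with $N>2m$. Let $y$ be the class of the Hochschild cycle $u\otimes u$.

The Morita isomorphism is given by the generalized trace \cite[\S1.2]{Loday}, and there are no signs because all the degrees are even. So $\THH(\Xi)$ carries $y$ to the class of
\[\sum_{i,j}U_{ij}\otimes U_{ji}=x\otimes1+1\otimes x.\]
The first term is a boundary, and the second generates $H_{4m+1}(LS^{4m+1})$. As $e$ is split surjective, the class
\[(aep^!)_\ast y=(e\circ\THH(\Xi))_\ast y\]
is a generator. On the other hand, $e_\ast y$ lies in $H_{4m+1}(S^{2m+1})=0$, so $(\tau_pe)_\ast y=0$.
\end{proof}

\begin{thm}\label{thm:connected} For every $m\geq1$ there are finite maps $f\colon X\to Y$ and $g\colon Y\to Z$ of finite spaces such that $X$, $Y$, $Z$, and all the fibers are $(2m-1)$-connected, and $\tau_{gf}$ and $\tau_f\tau_g$ differ on rational homology.
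\end{thm}
\begin{proof} Let $B=S^{2m+1}$ and $k=2m$, and let $p$ and $y$ be as in Lm.~\ref{lem:highdefect}. The space $LB$ is $(2m-1)$-connected. So there are a $(2m-1)$-connected finite space $T$, a map $T\to LB$, and a class $y'\in H_{4m+1}(T)$ that maps to $y$. Let $\lambda\colon T\times S^1\to B$ be the adjoint map, and form the exact functor
\[\Psi=(\lambda\times\id)_!\circ(\id_{\PP(T)}\otimes\Theta)\colon\PP(T\times S^k)\to\PP(B\times S^k).\]
It carries $G$ to $G$. Put $Z=T\times S^k$, and let $(g,r)\colon Y\to Z\times(B\times S^k)$ realize $\Psi$, with $N\geq2m$. Let $f\colon X\to Y$ be the pullback of $p\times\id_{S^k}$ along $r$, with projection $r'\colon X\to E\times S^k$. The space $Z$ and the fibers of $f$ and $g$ are $(2m-1)$-connected, so $Y$ and $X$ are as well.

By Lm.~\ref{lem:defect} and Pr.~\ref{prp:realize}(3), the maps
\[r'\circ(\tau_{gf}-\tau_f\tau_g)\qquad\text{and}\qquad(\delta_p\wedge e)\circ\THH(\Psi)\circ c\]
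agree on homology in positive degrees. By Pr.~\ref{prp:key}, the map $(\id\wedge\pi e)\circ\THH(\Psi)\circ c$ carries $y'\times[S^k]$ to
\[(L\lambda\circ\ell)_\ast y'\times[S^k]=y\times[S^k].\]
So $(\id\wedge\pi)r'(\tau_{gf}-\tau_f\tau_g)$ carries $y'\times[S^k]$ to $(\delta_p)_\ast y\times[S^k]$. This class has infinite order by Lm.~\ref{lem:highdefect}.
\end{proof}

To obtain manifold fibers, we double the fibers of the test fibration.

\begin{rec}\label{rec:dual} Each $V\in\PP(K)$ has a dual $V^\vee\in\PP(K)$, characterized by an equivalence of spectra $\hom(V,M)\simeq\colim_K(V^\vee\wedge M)$ that is natural in the local system $M$. This is Costenoble--Waner duality \cite[Ch.~18]{MS}. We have $G_a^\vee\simeq G_a$ naturally in $a$, so duality commutes with pushforward. It also commutes with pullback along a finite covering $q$, because $q_!\simeq q_\ast$.

Suppose $U\subset\RR^n$ is a compact smooth submanifold of codimension zero. Its double $DU$ is a closed smooth manifold, and the fold map makes it a retractive space over $U$. Poincar\'e--Lefschetz duality with coefficients in local systems of spectra \cite[\S18.6]{MS} says that
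\[\Sigma^\infty_UDU\simeq\Sigma^n\bS_U^\vee.\]
\end{rec}

\begin{thm}\label{thm:manifold} For every $k\geq2$ there are a map $g\colon Y\to S^k$ whose fiber is equivalent to a closed smooth manifold, and a double covering $f\colon X\to Y$, such that $\tau_{gf}$ and $\tau_f\tau_g$ differ on $H_k(S^k;\QQ)$.
\end{thm}
\begin{proof} Model the fiber of $g_k$ by a finite simplicial complex of dimension $d$. For $n$ large and even, let $U$ be a smooth regular neighborhood of it in $\RR^n$. Then $U$ has handles of index at most $d$. So $DU$ is obtained from $U$ by attaching cells of dimensions between $n-d$ and $n$.

For $z\in S^k$, let $F_z$ be the fiber of $g_k$. Consider the space of pairs consisting of a retractive space $W$ over $F_z$, with finitely many cells in this range of dimensions, and an equivalence $\Sigma^\infty_{F_z}W\simeq\Sigma^n\bS_{F_z}^\vee$. This space is nonempty by \ref{rec:dual}, and by Lm.~\ref{lem:range} it is $k$-connected once $n$ is large. These spaces form a local system on $S^k$, which therefore has a section. The section is a retractive space $Y$ over $Y_k$ whose fibers over $S^k$ are equivalent to $DU$. Let $(g,r)$ be the composite of $Y\to Y_k$ with $(g_k,r_k)$. By construction,
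\[r_!g^\ast\simeq\Psi\oplus\Sigma^n\Psi^\vee,\qquad\text{where}\quad\Psi=r_{k!}g_k^\ast.\]
Up to constant summands and even suspensions, this is $\Theta\oplus\Theta^\vee$.

Let $h$ and $q$ be as in \ref{nul:covers}, with $q$ of degree $2$. Let $f$ be the pullback of $q$ along $r$, with projection $r'\colon X\to S^1\times S^k$. Let $b$ generate $H^k(S^k)$. For a local system $\Phi$ with values in $\PP(S^k)$, put
\[\kappa(\Phi)=(e\circ\THH(\Phi\oplus\Phi^\vee)\circ c)^\ast b.\]
The identity functor, viewed as a local system, is its own dual. By \ref{nul:covers} and Lm.~\ref{lem:diagonal}, we therefore have
\[(hr\tau_g)^\ast b=\kappa(\id)=2b\qquad\text{and}\qquad(hr'\tau_{gf})^\ast b=\kappa(\Phi_{Cx})=0.\]
But $hr'=hrf$, and $\tau_f^\ast f^\ast$ is multiplication by $2$. Hence $(hr'\tau_f\tau_g)^\ast b=4b$.
\end{proof}

\section{No additive transfer is transitive}\label{sec:nogo}

One might still hope that some other transfer makes cohomology into a Green functor. The following conditions are the cohomological forms of three of the axioms of Becker and Schultz \cite{BS}. We will not need their product axiom.

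\begin{dfn}\label{dfn:system} Suppose $\Lambda$ is an abelian group. A \emph{system of transfers} on $H^\ast(-;\Lambda)$ assigns to each finite map $g\colon Y\to Z$ of finite spaces a homomorphism $g_\sharp\colon H^\ast(Y;\Lambda)\to H^\ast(Z;\Lambda)$ of degree zero, subject to the following conditions.
\begin{enumerate}
\item (Naturality.) For a pullback square \eqref{eq:square}, we have $h^\ast f_\sharp=f'_\sharp h'^\ast$.
\item (Normalization.) The transfer of an identity map is the identity.
\item (Additivity.) If $Y=Y_1\cup_{Y_0}Y_2$ is a pushout of finite maps $g_i\colon Y_i\to Z$, then
\[g_\sharp(y)=g_{1\sharp}(y|_{Y_1})+g_{2\sharp}(y|_{Y_2})-g_{0\sharp}(y|_{Y_0}).\]
\end{enumerate}
\end{dfn}

\begin{thm}\label{thm:nogo} If $\Lambda\neq0$, then no system of transfers on $H^\ast(-;\Lambda)$ satisfies $(gf)_\sharp=g_\sharp f_\sharp$ for all finite maps $g$ and all finite coverings $f$.
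\end{thm}
\begin{proof} Suppose given such a system. Fix $k\geq2$, a nonzero class $b\in H^k(S^k;\Lambda)$, and an even integer $N\geq k+2$. For a map $(g,\rho)\colon Y\to Z\times S^k$ with $Z$ and $g$ finite, set
\[\kappa(Y)=g_\sharp\rho^\ast b\in H^k(Z;\Lambda).\]
This is natural in $Z$, and it is additive for pushouts over $Z\times S^k$. It vanishes when $Y$ is pulled back along $Z\to\ast$, since $H^k(\ast;\Lambda)=0$.

By Lm.~\ref{lem:range}, a local system $\Phi$ on $S^k$ or $S^k\vee S^k$ with value $G_B^{\oplus n}$ has a realization $Y(\Phi)$ whose fiber is the wedge of $B$ with $n$ copies of $S^N$, and this lift of $\Sigma^N\Phi$ is unique up to equivalence. Realization therefore commutes with pushforward in $B$ and with pullback along connected finite coverings of $B$.

Now let $Z=S^k$ and $B=S^1\times S^k$, and let $h$, $q$, and $n\geq 2$ be as in \ref{nul:covers}. Regard spaces over $Z\times B$ as spaces over $Z\times S^k$ by means of $h$. The space $Y(h_!\Phi)$ is the pushout of
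\[Y(\Phi)\leftarrow Z\times B\to Z\times S^k,\]
and $\kappa$ vanishes on the last two terms. So $\kappa(Y(\Phi))=\kappa(Y(h_!\Phi))$. Put $Y=Y(\Theta)$, with structure map $(g,r)$, and let $f\colon X\to Y$ be the pullback of $q$ along $r$. Then $X\simeq Y(q^\ast\Theta)$. By \ref{nul:covers} and Lm.~\ref{lem:diagonal},
\[\kappa(Y)=\kappa(Y(\id))\qquad\text{and}\qquad\kappa(X)=\kappa(Y(\Phi_{Cx}))=0.\]

The fiber of $Y(\id)$ over $z$ is $S^k$ with a copy of $S^N$ attached at $z$. That is, $Y(\id)$ is the pushout of
\[Z\times S^k\leftarrow Z\to Z\times S^N,\]
where the last two terms map to $Z\times S^k$ through the diagonal of $Z$. The first term has $\kappa=0$. The second has $\kappa=b$, by normalization. Write each sphere $S^j$ as the pushout of $\ast\leftarrow S^{j-1}\to\ast$, beginning with $S^{-1}=\varnothing$. Then additivity shows that the third term has $\kappa=\chi(S^N)b=2b$. Hence $\kappa(Y)=b$.

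Since $k\geq2$, a class in $H^k(B;\Lambda)$ is determined by its restriction to $\{1\}\times S^k$. Over this subspace $q$ is a trivial covering, so $q_\sharp q^\ast h^\ast b=n\,h^\ast b$. By naturality, $f_\sharp f^\ast(hr)^\ast b=n\,(hr)^\ast b$. Transitivity now gives
\[0=\kappa(X)=g_\sharp f_\sharp f^\ast(hr)^\ast b=n\,\kappa(Y)=nb.\]
Taking $n=2$ and $n=3$, we find that $b=0$. This is a contradiction.
\end{proof}

The Becker--Gottlieb transfer satisfies the conditions of Df.~\ref{dfn:system}. So this argument gives a second proof of Th.~\ref{thm:explicit}(1), one that does not use \ref{rec:thh}.

\section{An epilogue about the positive results}

Klein, Malkiewich, and Ramzi \cite{KMR} show that the Euler characteristic is multiplicative in fiber sequences of finitely dominated spaces, and that this is equivalent to \eqref{eq:trans} on $\pi_0$. Together with Ths.~\ref{thm:explicit} and \ref{thm:circle}, their theorem shows that the transfer is transitive on $\pi_k$ for all perfect maps exactly when $k\leq0$. Our example on $\pi_1$ is detected by a class of order $2$. We have not decided whether there are examples in that degree at odd primes.

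The idea of approaching \eqref{eq:trans} through free loop spaces is taken from \cite{LM} and \cite{CCRY}. It gives two sufficient conditions, both of which can be read off from Lm.~\ref{lem:defect}(1). One is that $f^!$ commute with evaluation. The implication from (3) to (1) in Th.~\ref{thm:criterion} is only a mild sharpening of this; what is new there is the converse. The other is that $g^!$ preserve constant loops, which is the reason that smooth bundles behave well. We have not characterized the maps $g$ that satisfy \eqref{eq:trans} for every $f$.

Finally, the automorphism $1+tx$ that defines the test fibration is of a familiar kind. Such units are the source of the Hochschild homology in Waldhausen's stable $K$-theory \cite{WalII}, and of the free loop space in Goodwillie's calculation of the derivative of $A$-theory \cite{Goo}. Those calculations suggested Pr.~\ref{prp:key}, although its proof does not depend on them.

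\end{document}
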